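# The Kodaira Dimension of Moduli Spaces of Shtukas of Large Level

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Moduli spaces of shtukas are the function field counterparts of Shimura varieties. They are attached to a curve $X$ over $\mathbb F_q$, a reductive group $G$, finitely many points of $X$ (the legs), a coweight for each leg, and a level $N\subset X$. This paper is about their Kodaira dimension.

Over the complex numbers, Tai [AMRT, Chapter IV] and Mumford [Mu] proved that a locally symmetric variety is of general type once its level is large enough. For Drinfeld modular curves the analogous statement can be read off from the genus formulas (see [Ge]). We know of no such theorem for moduli spaces of shtukas of arbitrary type. The difficulty lies at infinity. These spaces are in general not even of finite type. The compactifications of Drinfeld [Dr], L. Lafforgue [La] and Ngo Dac [ND] depend on a truncation, and their singularities are hard to control when a level structure is present. Resolution of singularities is not available either.

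We will prove the analogue of the Tai–Mumford theorem for every split reductive group, arbitrary coweights and any number of distinct legs. A component of the moduli space is of general type as soon as
$$\deg N>c\,(g+\iota+1).$$
Here $g$ is the genus of $X$, the number $\iota$ measures the instability of the generic bundle of the component and does not change with the level, and $c$ depends only on the group and the coweights. For general linear groups we bound $\iota$ as well, so that all components are of general type for all but finitely many levels.

We will compactify inside a product of Grassmannians, by restricting global sections to $N$. This is the usual way of proving quasi-projectivity at large level (cf. [Va]). The new point is that on this compactification all obstructions to extending pluricanonical forms are bounded by a small multiple of the Plücker class. Our other tools are the equivariant resolution of Schubert varieties by galleries [GL] and invariant theory over valuation rings [Al].

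Section 2 contains the notation and an outline of the proof. The local models are resolved in Section 3, and the compactification is constructed in Section 4. In Section 5 we compare the boundary with the local model, and in Section 6 we use this comparison to extend differential forms. The main theorem and its consequences are in Section 7.

## 2. Preliminaries

Let $X$ be a smooth, projective, geometrically connected curve of genus $g$ over $\mathbb F_q$, and let $G$ be a split connected reductive group over $\mathbb F_q$. We write $H$ for its adjoint group, $V$ for the Lie algebra of $H$, and $n=\dim V$. In every characteristic the adjoint representation is a closed immersion $H\to \mathrm{SL}(V)$.

Fix an algebraically closed field $k\supset\mathbb F_q$, distinct points $x_1,\dots,x_r\in X(k)$ and dominant coweights $\mu_1,\dots,\mu_r$ of $G$, not all central. Let $\mathrm{Gr}_{\mu}$ be the orbit of $t^{\mu}$ under $G(k[[t]])$ in the affine Grassmannian, and put
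$$S^\circ:=\mathrm{Gr}_{\mu_1}\times\dots\times\mathrm{Gr}_{\mu_r},\qquad d:=\dim S^\circ=\sum_i\langle2\rho,\mu_i\rangle>0 .$$
The map $G\to H$ is an isomorphism on root groups, so it identifies these orbits with the corresponding orbits for $H$.

Let $N\subset X$ be a finite closed subscheme which avoids the $x_i$. If $E$ is a $G$-bundle on $X\times\Sigma$, where $\Sigma$ is a $k$-scheme, then ${}^\tau E$ denotes its pull-back by the $q$-Frobenius of $\Sigma$. A *shtuka of level $N$* over $\Sigma$ consists of

- a $G$-bundle $E$ on $X\times\Sigma$,
- an isomorphism $\varphi:{}^\tau E\to E$ away from the $x_i$, such that $E$ has position $\mu_i$ relative to ${}^\tau E$ at $x_i$,
- a trivialization $\psi$ of $E$ on $N\times\Sigma$ with $\psi\circ\varphi={}^\tau\psi$.

We denote the stack of these objects by $\mathrm{Sht}_N$. It is open and dense in the stack obtained by allowing positions $\le\mu_i$, so the distinction is irrelevant for us.

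**Proposition 1.** *The stack $\mathrm{Sht}_N$ is a Deligne–Mumford stack, locally of finite type and smooth of pure dimension $d$ over $k$. The map $\mathrm{Sht}_N\to\mathrm{Sht}_\emptyset$ is a finite étale cover.*

*Proof.* [Va, Proposition 2.16 and Theorem 2.20]. $\square$

Let $Y$ be a connected component of $\mathrm{Sht}_N$. We define $\iota=\iota(Y)$ as the least integer bounding the absolute values of the Harder–Narasimhan slopes of the vector bundle $V_E:=E\times^GV$ at the geometric generic point of $Y$. It depends only on the component of $\mathrm{Sht}_\emptyset$ below $Y$.

Suppose $\deg N>2\iota+2g$. A twist of this bundle by a divisor of degree $\iota+2g$ is globally generated, and its sections are determined by their restrictions to $N$. An automorphism of the generic shtuka therefore acts trivially on $V_E$. It is then central, hence constant, hence trivial. So $Y$ contains a dense open subscheme, and we write $K$ for its function field.

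By a *divisorial valuation* $v$ of $K$ we mean the order along a prime divisor on some normal model of $K$. Its valuation ring $O_v$ is essentially smooth over $k$. We set
$$\omega_K:=\textstyle\bigwedge^d\Omega_{K/k},\qquad \omega_v:=\bigwedge^d\Omega_{O_v/k}.$$
A form in $\omega_K^{\otimes m}$ is *regular* if it lies in $\omega_v^{\otimes m}$ for all $v$. We call $Y$ *of general type* if the dimension of the space of regular forms is at least a positive multiple of $m^d$ for all large and sufficiently divisible $m$. This is the usual notion whenever $K$ has a smooth projective model.

From now on $E$ denotes the generic shtuka over $K$, and $F:={}^\tau E$. The bundle $F$ and its trivialization on $N$ are defined over the subfield $K^q\supset k$. Every $\partial\in\mathrm{Der}_k(K)$ kills $K^q$, so it acts on the sections of all bundles associated with $F$. Twisting $S^\circ$ by the restriction of $F$ to the formal discs at the legs gives a variety $S_F^\circ$ over $K^q$. The modification $E$ of $F$ is a point $y\in S^\circ_F(K)$. Differentiating $y$ gives a $K$-linear map
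$$\theta:\mathrm{Der}_k(K)\to T_yS^\circ_F .$$

**Lemma 2.** *The map $\theta$ is an isomorphism.*

*Proof.* Pull the shtuka back along $K\to K[\epsilon]$, $f\mapsto f+\epsilon\,\partial f$. The resulting deformation of $F$ with its trivialization is constant. If $\theta(\partial)=0$, then so is the deformation of $y$. Since $(E,\varphi,\psi)$ is obtained from these data by gluing, the deformation of the shtuka is trivial, and $\partial=0$. Both spaces have dimension $d$. $\square$

The proof of the main theorem runs as follows. By Lemma 2, the line $\omega_K^{\otimes2}$ can be identified with a quotient of determinants of spaces of sections of twists of $V_E$ and $V_F$. On our compactification these determinants give a big class $L$ and, approximately, its Frobenius pull-back $qL$. So we expect bicanonical forms from the class $(q-1)L$. There are two possible obstructions: the singularities of the closure of $S^\circ$, and the degeneration of $F$ at the boundary. The first will turn out to be harmless. The second costs an arbitrarily small multiple of $qL$ when the level is large.

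Throughout, a *constant* is a positive integer that depends only on $G$ and the $\mu_i$.

## 3. Singularities in the interior

Choose a constant $a$ with $a\ge|\langle\alpha,\mu_i\rangle|$ for all roots $\alpha$ and all $i$, and put
$$A:=\prod_{i=1}^r A_i,\quad A_i:=k[t]/(t^{2a}),\qquad \mathbf H:=H(A),\qquad \mathbf V:=V\otimes A .$$
We regard $\mathbf H$ as an algebraic group over $k$. It is a closed subgroup of $\mathrm{GL}(\mathbf V)$ and has no nontrivial characters.

A point of $S^\circ$ defines, through the adjoint representation, an $r$-tuple of lattices between $t^aV[[t]]$ and $t^{-a}V[[t]]$. Multiplying by $t^a$ we obtain a subspace of $\mathbf V$. This gives a map $\lambda$ from $S^\circ$ to a Grassmannian of $\mathbf V$, whose tautological subbundle we denote by $\mathcal T$.

The next proposition is a form of the known fact that affine Schubert varieties have canonical Gorenstein singularities (cf. [Fa], [Zh]). We include a proof which works in all characteristics.

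**Proposition 3.** *The differential of $\lambda$ is injective. If $a$ is large enough, there is a smooth projective $\mathbf H$-variety $S$ with dense orbit $S^\circ$ such that $\lambda$ extends to $S$, and there is an $\mathbf H$-equivariant homomorphism*
$$\beta:\det\lambda^*\mathcal T\to\omega_S^{\otimes2}$$
*which is an isomorphism on $S^\circ$.*

*Proof.* By taking products we may assume $r=1$. Write $\mu=\mu_1$. Let $0=u_0<\dots<u_m=1$ consist of $0$, $1$ and those $u\in[0,1]$ for which $u\langle\alpha,\mu\rangle\in\mathbb Z$ for some root $\alpha$ with $\langle\alpha,\mu\rangle\ne0$.

For $u\in[0,1]$, consider the parahoric subgroup of $H(k((t)))$ generated by the integral points of the maximal torus and the root groups of depth $\lceil u\langle\alpha,\mu\rangle\rceil$. Call it $P_j$ if $u=u_j$, and $Q_j$ if $u_j<u<u_{j+1}$. Then $P_0=H(k[[t]])$, $P_m=t^\mu P_0t^{-\mu}$ and $Q_j\subset P_j\cap P_{j+1}$.

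The tangent space of $S^\circ$ at $t^\mu$ is $\operatorname{Lie}P_0/(\operatorname{Lie}P_0\cap\operatorname{Lie}P_m)$. Since $\operatorname{ad}:V\to\operatorname{End}V$ is injective, $\operatorname{ad}\xi$ preserves the lattice $\operatorname{Lie}P_m$ only if $\xi\in\operatorname{Lie}P_m$. This proves the first assertion.

Following [GL], put
$$S:=P_0\times^{Q_0}P_1\times^{Q_1}\cdots\times^{Q_{m-2}}P_{m-1}/Q_{m-1}.$$
This is an iterated bundle of flag varieties. The tangent weights of $P_j/Q_j$ are the roots in
$$\Phi_j:=\{\alpha\,;\ \langle\alpha,\mu\rangle>0,\ u_j\langle\alpha,\mu\rangle\in\mathbb Z\},$$
and those of $P_{j+1}/Q_j$ are the roots in $-\Phi_{j+1}$. In particular $\dim S=d$.

The map $(p_j)\mapsto p_0\cdots p_{m-1}t^\mu$ sends $S$ to the affine Grassmannian. The stabilizer $P_0\cap P_m$ of $t^\mu$ is contained in every $Q_j$. Hence the orbit of the base point of $S$ maps isomorphically to $S^\circ$, and it is open for dimension reasons. Thus $\lambda$ extends to $S$. For large $a$ the action of $P_0$ factors through $\mathbf H$.

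Conjugating the Lie algebras of $P_j$ and $Q_j$ by the successive products of the $p_i$ gives families of lattices $\mathfrak p_j\supset\mathfrak q_j\subset\mathfrak p_{j+1}$ on $S$. Here $\mathfrak p_0$ is constant and $\mathfrak p_m$ defines $\lambda$. Let $\mathcal A_j(\chi)$ be the line bundle on $S$ associated with a character $\chi$ of $Q_j$, and let $\eta_j$ be the sum of the roots in $\Phi_j$. In additive notation we have equivariant isomorphisms
$$-\omega_S=\sum_{j=0}^{m-1}\mathcal A_j(\eta_j),$$
$$-\det\lambda^*\mathcal T=\sum_{j=0}^{m-1}\big(\det(\mathfrak p_j/\mathfrak q_j)-\det(\mathfrak p_{j+1}/\mathfrak q_j)\big)=\sum_{j=0}^{m-1}\mathcal A_j(\eta_j+\eta_{j+1}).$$
Set $\chi_j:=\eta_0-\eta_j$. Since $\chi_0=\chi_m=0$, we get
$$2\omega_S-\det\lambda^*\mathcal T=\sum_{j=1}^{m-1}\big(\mathcal A_j(\chi_j)-\mathcal A_{j-1}(\chi_j)\big).$$

Now $\chi_j$ is the sum of the roots in $\Phi_0\setminus\Phi_j$. Let $\alpha\in\Phi_j$. If a root in $\Phi_0\setminus\Phi_j$ pairs negatively with $\alpha^\vee$, then its reflection in $\alpha$ lies in the same set and has the opposite pairing. Hence $\langle\chi_j,\alpha^\vee\rangle\ge0$.

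The groups $Q_{j-1}$ and $Q_j$ map to opposite parabolic subgroups of the reductive quotient of $P_j$. By the Borel–Weil theorem there is therefore a regular function $f_j$ on $P_j$ with $f_j(1)=1$ and
$$f_j(q'pq)=\chi_j(q')^{-1}f_j(p)\chi_j(q)^{-1}\qquad(q'\in Q_{j-1},\ q\in Q_j).$$
Then $f_j(p_j)$ is an invariant section of the $j$-th summand, and it is nonzero at the base point. The product of these sections is $\beta$. $\square$

We fix $a$, $S$ and $\beta$ as in the proposition, together with an equivariant closed embedding $S\subset\mathbb P(R)$ into the space of lines of a representation $R$ of $\mathbf H$. Since $\mathbf V$ is faithful, $R$ is a subquotient of a direct sum of tensor products of copies of $\mathbf V$ and its dual. We also fix homogeneous generators $\sigma_1,\dots,\sigma_s$ of the invariant ring $k[V^n]^H$, including the determinant. Let $\ell\ge2$ be a constant bounding their degrees.

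## 4. Compactification of $Y$

Put
$$B_0:=a(x_1+\dots+x_r),\qquad b:=\deg B_0,\qquad \gamma:=2g+1 .$$
Let $M>2$ be a constant, to be chosen in Section 7. Take a divisor $D$ on $X$, defined over $\mathbb F_q$ and disjoint from $N$, with
$$\deg D=\iota+2\gamma+M+b .$$
Such a divisor exists because $X$ has divisors of every degree. Until the proof of Theorem 8 we assume
$$\deg N>\ell\,(\deg D+b).\tag{1}$$

For a divisor $B$ supported on the legs, let $|B|$ be the sum of the absolute values of its coefficients. If $|B|\le b+\gamma+M$, a comparison of slopes gives
$$H^1(X_K,V_F(D+B))=0,\qquad H^0(X_K,V_F(D+B-N))=0 .$$
The same holds for $V_E(D)$. Put $\Pi:=V\otimes H^0(N,\mathcal O_N)$, a vector space over $\mathbb F_q$. By restricting to $N$ we regard
$$W_B:=H^0(X_K,V_F(D+B)),\qquad W:=H^0(X_K,V_E(D))$$
as subspaces of $\Pi\otimes K$. Since $\varphi$ respects the trivializations, we have
$$W_{-B_0}\subset W\subset W_{B_0}.$$

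These finitely many subspaces define a rational map from $Y$ to a product of Grassmannians. Let $Z$ be a normal projective model of $K$ on which it is a morphism. The subspaces extend to subbundles $\mathcal W_B$ and $\mathcal W$ of $\Pi\otimes\mathcal O_Z$, and the line bundles
$$L_B:=-\det\mathcal W_B,\qquad L:=-\det\mathcal W$$
are globally generated. For elements of $\operatorname{Pic}(Z)\otimes\mathbb Q$ we write $L'\le L''$ if a positive multiple of $L''-L'$ has a nonzero section.

**Lemma 4.** *The bundle $L$ is big, and $L_0=qL$.*

*Proof.* Suppose a derivation $\partial$, acting on $\Pi\otimes K$ through the second factor, preserves $W$. It preserves each $W_B$, as these are defined over $K^q$. So it preserves the subspace $W/W_{-B_0}$ of $W_{B_0}/W_{-B_0}$, which is $\lambda(y)$. Proposition 3 and Lemma 2 give $\partial=0$. Hence the map to the Grassmannian defined by $\mathcal W$ is generically finite, and $L$ is big.

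Since $D$ is defined over $\mathbb F_q$, the subbundle $\mathcal W_0$ is the Frobenius pull-back of $\mathcal W$. This gives the second assertion. $\square$

The following lemma is where a large level pays off. Put $\varepsilon:=(1+2/M)^b-1$.

**Lemma 5.** *If $|B|\le b$, then $(1-\varepsilon)qL\le L_B\le(1+\varepsilon)qL$.*

*Proof.* Let $|B|<b$ and let $x$ be a leg. For $|j|\le\gamma+M$ put $p_j:=L_{B+jx}$, and let $\Delta_j:=p_{j+1}-p_j$. All $p_j$ are $\ge0$.

For every $e\ge\gamma$ there is a function on $X_k$ with a pole of exact order $e$ at $x$ and no other poles. Multiplication by it is an endomorphism of $\Pi\otimes\mathcal O_Z$. It induces a homomorphism
$$\mathcal W_{B+(j+1)x}/\mathcal W_{B+jx}\to\mathcal W_{B+(j+e+1)x}/\mathcal W_{B+(j+e)x},$$
whenever the indices are in range. This is an isomorphism at the generic point, where both sides are the fibre of $V_F$ at $x$. Taking determinants, we get
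$$\Delta_{j+e}\le\Delta_j\qquad(e\ge\gamma).\tag{2}$$

Summing (2) for $e=\gamma$ and $-\gamma\le j<0$ gives $p_\gamma+p_{-\gamma}\le2p_0$, so $p_{\pm\gamma}\le2p_0$. For $i\in\{-1,0\}$, (2) now yields
$$M\Delta_i\ge\sum_{j=\gamma}^{\gamma+M-1}\Delta_j=p_{\gamma+M}-p_\gamma\ge-2p_0,$$
$$M\Delta_i\le\sum_{j=-\gamma-M}^{-\gamma-1}\Delta_j=p_{-\gamma}-p_{-\gamma-M}\le2p_0 .$$
Thus $(1-2/M)L_B\le L_{B\pm x}\le(1+2/M)L_B$. Starting from $L_0=qL$, apply this at most $b$ times and use $(1-2/M)^b\ge1-\varepsilon$. $\square$

## 5. Degeneration at the boundary

The shtuka need not extend over a given divisorial valuation of $K$. We will show that near the legs $F$ nevertheless has an approximate integral trivialization, and that the error is bounded by a single Cartier divisor on $Z$.

Choose uniformizers and local generators of $\mathcal O(D)$ at the legs, all defined over $k$. The restriction of $F$ to $2B_0$ gives an $\mathbf H$-torsor over $K^q$. We indicate twisting by this torsor with a subscript $F$. The vector bundles
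$$\mathcal J:=\mathcal W_{B_0}/\mathcal W_{-B_0},\qquad \mathcal J_i:=\mathcal W_{B_0}/\mathcal W_{B_0-x_i}$$
have generic fibres $\mathbf V_F$ and $V_F|_{x_i}$. Volume forms on $\mathbf V$ and $V$ are invariant, so they trivialize the determinants of these fibres. We define Cartier divisors $\Theta_0,\dots,\Theta_r$ on $Z$ by
$$\det\mathcal J=\mathcal O_Z(-\Theta_0),\qquad \det\mathcal J_i=\mathcal O_Z(-\Theta_i)$$
as subsheaves of $K$. Their classes are $L_{B_0}-L_{-B_0}$ and $L_{B_0}-L_{B_0-x_i}$. By Lemma 5,
$$\Theta_i\le2\varepsilon qL\qquad(i=0,\dots,r).\tag{3}$$

Let $v$ be a divisorial valuation with uniformizer $\pi$. It has a centre on $Z$. For a vector bundle on $Z$, a subscript $v$ denotes the pull-back to $O_v$. In particular $\mathcal W_{B,v}=W_B\cap(\Pi\otimes O_v)$.

**Proposition 6.** *There is a constant $C_1$, independent of $M$, with the following property. Put*
$$\Theta:=\Theta_0+C_1(\Theta_1+\dots+\Theta_r).$$
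*For every $v$ we have $\delta:=v(\Theta)\ge0$. Moreover, there are a valuation ring $O'$ dominating $O_v$, with fraction field $K'$, and a trivialization of the $\mathbf H$-torsor over $K'$ in which*
$$\pi^{\delta}\,\mathbf V\otimes O'\subset\mathcal J_v\otimes O'\subset\pi^{-\delta}\,\mathbf V\otimes O' .$$

*Proof.* We first observe that invariants of integral sections are integral. Let $w_1,\dots,w_n\in\mathcal W_{B_0,v}$, and let $\sigma$ be one of the $\sigma_j$, of degree $e$. Then $\sigma(w_1,\dots,w_n)$ is a section of $\mathcal O(e(D+B_0))$ on $X_K$, and its restriction to $N$ has coefficients in $O_v$. By (1), restriction to $N$ is an injective $k$-linear map on $H^0(X_k,\mathcal O(e(D+B_0)))$. Hence
$$\sigma(w_1,\dots,w_n)\in H^0(X_k,\mathcal O(e(D+B_0)))\otimes_kO_v.\tag{4}$$
In particular, its jets at the legs have coefficients in $O_v$.

Fix a leg $x_i$. Choose $\mathbf w=(w_1,\dots,w_n)$ in $\mathcal W_{B_0,v}$ lifting a basis of $\mathcal J_{i,v}$. Then
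$$\delta_i:=v(\Theta_i)=v(\det\mathbf w(x_i)),$$
and $\delta_i\ge0$ by (4).

The pair consisting of the $H$-torsor at $x_i$ and the vectors $\mathbf w(x_i)$ is a $K$-point of the stack $[V^n/H]$. By (4), its image in $\operatorname{Spec}k[V^n]^H$ is integral. The map from this stack to the invariant quotient is universally closed, because $H$ is reductive [Al, Main Theorem (1) and Section 9]. So there is a valuation ring $O'$ dominating $O_v$, with algebraically closed fraction field $K'$, over which the point extends. Every $H$-torsor over $O'$ is trivial. We thus obtain a trivialization at $x_i$ in which $\mathbf w(x_i)$ has coordinates in $O'$. The same ring $O'$ can be used for all legs.

Next we lift this trivialization to the jet. Let $U\subset V^n$ be the variety of bases of $V$. Then $U\to U/H$ is an $H$-torsor of affine varieties, and $k[U/H]$ is generated by the $\sigma_j$ and $\det^{-1}$. The morphism of $k$-varieties
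$$U(A_i)\to U\times_{U/H}(U/H)(A_i)$$
is a torsor under the split unipotent group $\ker(H(A_i)\to H)$, and its target is affine. So it has a section, which we fix independently of $X$, $Y$ and $v$.

Apply this section to the pair formed by $\mathbf w(x_i)$ and the class of the jet of $\mathbf w$. This gives a trivialization of the torsor over $A_i\otimes K'$. In it, the coordinates of the jet of $\mathbf w$ are fixed polynomials over $k$ in elements of $O'$ and in $(\det\mathbf w(x_i))^{-1}$.

For an arbitrary $w\in\mathcal W_{B_0,v}$, Cramer's rule gives
$$w=\sum_{j}\frac{\det(w_1,\dots,w_{j-1},w,w_{j+1},\dots,w_n)}{\det\mathbf w}\,w_j .$$
The jets of the numerators are integral by (4), and the jet of $(\det\mathbf w)^{-1}$ has coefficients in $\pi^{-2a\delta_i}O_v$. Doing this at all legs, we find a constant $C$ such that
$$\mathcal J_v\otimes O'\subset\pi^{-e}\,\mathbf V\otimes O',\qquad e:=C(\delta_1+\dots+\delta_r).$$

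Let $\nu:=\dim\mathbf V$. A basis of $\mathcal J_v$ has a determinant of valuation $v(\Theta_0)$. Hence $v(\Theta_0)+\nu e\ge0$, and the formula for the inverse of a matrix shows that
$$\pi^{v(\Theta_0)+(\nu-1)e}\,\mathbf V\otimes O'\subset\mathcal J_v\otimes O' .$$
The proposition follows with $C_1=(\nu+1)C$. $\square$

## 6. Extension to the boundary

Put
$$\mathcal M:=\det(\mathcal W/\mathcal W_{-B_0})=L_{-B_0}-L .$$
The generic fibre of $\mathcal M$ is $\det\lambda(y)$. Since $\beta$ is equivariant, it descends to the twisted variety $S_F$. Evaluating it at $y$ and pulling back by $\theta$, we obtain an isomorphism
$$\mathcal M\otimes K\xrightarrow{\ \sim\ }\omega_K^{\otimes2}.\tag{5}$$

**Proposition 7.** *There is a constant $C_2$, independent of $M$, such that (5) maps $\mathcal M(-C_2\Theta)_v$ into $\omega_v^{\otimes2}$ for every divisorial valuation $v$.*

*Proof.* Let $\delta$, $O'$ and the trivialization be as in Proposition 6. The trivialization turns $y$ into a $K'$-point of the projective variety $S$, and this point extends to $\tilde y\in S(O')$.

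The space $W_{B_0}$ is defined over $K^q$, so the lattice $\mathcal W_{B_0,v}$ is stable under $\mathrm{Der}_k(O_v)$. So is its quotient $\mathcal J_v\subset\mathbf V_F$. Recall that $R$ is built from $\mathbf V$ by duals, tensor products, direct sums and passage to a subquotient. The same operations applied to $\mathcal J_v$ give a lattice $R_v\subset R_F$ which is stable under $\mathrm{Der}_k(O_v)$. They commute with the flat extension $O_v\to O'$. Hence there is a constant $C$ with
$$\pi^{C\delta}R\otimes O'\subset R_v\otimes O'\subset\pi^{-C\delta}R\otimes O' .\tag{6}$$

View $y$ as a line in $R_F$. For $\partial\in\mathrm{Der}_k(O_v)$, the tangent vector $\theta(\partial)$ is the homomorphism $y\to R_F/y$ induced by $\partial$. It is integral for the lattices induced by $R_v$. By (6), $\pi^{2C\delta}\theta(\partial)$ lies in $\tilde y^*T_{\mathbb P(R)}$. Since $S$ is smooth, $\tilde y^*T_S$ is a direct summand of this module, and so
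$$\pi^{2C\delta}\,\theta(\mathrm{Der}_k(O_v))\subset\tilde y^*T_S .$$
Taking determinants and dualizing, we obtain
$$\pi^{2dC\delta}\,\theta^*(\tilde y^*\omega_S)\subset\omega_v\otimes O' .$$

On the other hand, $\mathcal M_v$ is the determinant of $\lambda(y)\cap\mathcal J_v$. So Proposition 6 gives
$$\pi^{\nu\delta}\mathcal M_v\subset\tilde y^*\det\lambda^*\mathcal T,\qquad \nu=\dim\mathbf V .$$
Finally, $\beta$ is regular on all of $S$, so it maps $\tilde y^*\det\lambda^*\mathcal T$ into $\tilde y^*\omega_S^{\otimes2}$.

With $C_2:=\nu+4dC$, it follows that (5) maps $\pi^{C_2\delta}\mathcal M_v$ into $\omega_v^{\otimes2}\otimes O'$. As $O'\cap K=O_v$, the image lies in $\omega_v^{\otimes2}$. $\square$

## 7. Conclusions

It remains to compare the class $\mathcal M$ with the obstruction $C_2\Theta$.

**Theorem 8.** *Let $G$ be a split connected reductive group over $\mathbb F_q$, and let $\mu_1,\dots,\mu_r$ be dominant coweights, not all central. There is a number $c=c(G,\mu_1,\dots,\mu_r)$ with the following property. For every curve $X$ of genus $g$, all distinct legs $x_1,\dots,x_r\in X(k)$ and every level $N$ avoiding the legs, a connected component $Y$ of $\mathrm{Sht}_N$ is of general type if*
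$$\deg N>c\,(g+\iota(Y)+1).$$

*Proof.* Put $C_3:=1+2C_2(1+rC_1)$. This constant does not depend on $M$, so we can choose $M$ such that $C_3\varepsilon\le\frac14$. Then choose $c$ so that the hypothesis implies
$$\deg N>\ell\,(\iota+2\gamma+M+2b).$$
This is condition (1), and it also gives $\deg N>2\iota+2g$.

By Lemma 5 and (3),
$$\mathcal M-C_2\Theta\ \ge\ \big(q-1-C_3\varepsilon q\big)L\ \ge\ \big(\tfrac34q-1\big)L\ \ge\ \tfrac12L .$$
By Lemma 4, the line bundle $\mathcal M(-C_2\Theta)$ is therefore big on the $d$-dimensional projective variety $Z$. By Proposition 7, the sections of its $m$-th power inject into the space of regular $2m$-canonical forms of $K$. Hence $Y$ is of general type. $\square$

The number $\iota$ is constant in the tower above a component, and $X$ has only finitely many closed subschemes of bounded degree. This gives the analogue of the theorem of Tai and Mumford.

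**Corollary 9.** *Let $Y_0$ be a connected component of $\mathrm{Sht}_\emptyset$. For all but finitely many levels $N$ avoiding the legs, every component of $\mathrm{Sht}_N$ above $Y_0$ is of general type.*

For general linear groups, which include the shtukas of Drinfeld and Lafforgue, there is no need to fix a component.

**Corollary 10.** *Let $G=\mathrm{GL}_h$. There is a number $c'$, depending only on $G$, $g$ and the $\mu_i$, such that every component of $\mathrm{Sht}_N$ is of general type if $\deg N>c'$.*

*Proof.* We have to bound $\iota(Y)$. Since it does not depend on the level, we may enlarge $N$ and use the notation of Section 2. Regard $E$ and $F$ as vector bundles of rank $h$. They have the same degree, so the sum of all entries of the $\mu_i$ is zero. We have $F(-B')\subset E$ for an effective divisor $B'$ whose degree $b'$ depends only on the $\mu_i$.

Suppose two consecutive Harder–Narasimhan slopes of $E$ differ by more than $b'$. Let $E'\subset E$ be the corresponding subbundle, of corank $h'$, and put $F':={}^\tau E'$. Then $\operatorname{Hom}(F'(-B'),E/E')=0$, so $\varphi$ identifies $F'$ with $E'$ away from the legs.

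Trivialize $F$ on the formal discs at the legs, over $K^q$ and so that $F'$ becomes a coordinate subspace. Then $y$ becomes a $k$-morphism $\operatorname{Spec}K\to S^\circ$, which is dominant by Lemma 2. The image of a general lattice of $\mathrm{Gr}_{\mu_i}$ in a coordinate quotient of rank $h'$ has a determinant whose order is the sum of the $h'$ smallest entries of $\mu_i$. The total of these orders over all legs is negative, because not all $\mu_i$ are central. So $\deg E/E'>\deg F/F'$, which is absurd since $F/F'={}^\tau(E/E')$.

The slopes of $E$ therefore lie in an interval of length $(h-1)b'$. Up to twisting by line bundles, bundles of rank $h$ with this property on curves of genus $g$ form a bounded family. Hence the slopes of $V_E$ are bounded in terms of $h$, $g$ and $b'$, and Theorem 8 applies. $\square$

Taking for $k$ an algebraic closure of the function field of $X^r$, we obtain these statements for the geometric generic fibre of the moduli stack. They hold equally for the special fibres with distinct legs outside $N$, including those where some legs are Frobenius conjugates of others.

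We have made no attempt to find the best value of $c$. The full level structure was used in an essential way, to place all the spaces $W_B$ in one constant vector space. Our proof therefore does not cover level structures of type $\Gamma_0(N)$ or $\Gamma_1(N)$.
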